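\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{px}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\re}{Re}

\begin{document}
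\begin{center}
\textbf{DEGREE AND VALUATION OF THE SCHUR ELEMENTS\\ ON CALOGERO--MOSER FAMILIES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent ABSTRACT. We show that, for every cyclotomic Hecke algebra of every complex reflection group, the valuation and the degree of the Schur elements (functions $a$ and $A$) are constant on the Calogero--Moser families. We also prove Martino's conjecture that these families are unions of Rouquier blocks. In particular, we obtain a uniform proof that $a$ and $A$ are constant on the Rouquier blocks. As an application, the Calogero--Moser families of a finite Coxeter group with equal parameters are Lusztig's families, as conjectured by Gordon and Martino.

\section*{Introduction}

Lusztig's families of characters of a Weyl group have two generalizations to a complex reflection group $W$. The first consists of the blocks of a cyclotomic Hecke algebra over the Rouquier ring \cite{Ro1,BK}. The second, due to Gordon \cite{Go1}, consists of the blocks of the restricted rational Cherednik algebra, which are called Calogero--Moser families.

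Lusztig's functions $a$ and $A$ generalize as the valuation and the degree of the Schur elements. Their constancy on the Rouquier blocks has been established group by group. For the infinite series this is due to Brou\'e--Kim and Chlouveraki (cf.\ \cite{BK,Ch2}), and for the spetsial algebras of the spetsial exceptional groups to Malle and Rouquier \cite{MR}. The remaining cases were settled by Chlouveraki \cite{Ch1}, by a computer verification on each essential hyperplane.

Martino \cite{Ma} conjectured that every Calogero--Moser family is a union of Rouquier blocks. This is known for the infinite series \cite{Ma,Be} and, by computation, for the exceptional groups other than $G_{16},\dots,G_{19}$, $G_{21}$ and $G_{29},\dots,G_{37}$ (cf.\ \cite{BT}). The two partitions need not be equal, even for generic parameters \cite{Th}. For Coxeter groups, Gordon and Martino \cite{GM} conjectured that the Calogero--Moser families are exactly Lusztig's families. To our knowledge, this has remained open for $H_4$, $E_6$, $E_7$ and $E_8$.

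In this paper we prove that $a$ and $A$ are constant on the Calogero--Moser families, and that Martino's conjecture holds, for all groups and all cyclotomic specializations (Theorem~\ref{main}). Together, these statements contain the main theorem of \cite{Ch1} and extend it to a partition which can be strictly coarser. They also imply the conjecture of Gordon and Martino (Corollary~\ref{coxeter}). Our arguments use no tables of blocks or of Schur elements. They do use the general structure theorems on Hecke algebras recalled in section 1, whose known proofs depend on the classification.

The sum $a+A$ is given by a central element, so the difficulty lies in $A-a$, the number of non-zero roots of the Schur element. In section 3 we study the bimodules which shift the parameter of the Cherednik algebra by an integer $N$. In section 4 we show that the lowest order of an element generating such a bimodule at a fixed point of the Calogero--Moser space, added to the same quantity for $-N$, is $N(A-a)$ up to a bounded error. Since families correspond to fixed points, $A-a$ is constant on them. In section 5 we deduce Martino's conjecture from a theorem on the reduction modulo $p$ of the monodromy of Fuchsian systems, which is proved in the Appendix.

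Several ideas come from earlier work. Shift bimodules were related to resolutions of singularities by Gordon and Stafford \cite{GS}, and to Ringel duality by Losev \cite{Lo}. For $G(d,1,r)$, Gordon \cite{Go2} interpreted the function $a$ through the fixed points of a quiver variety. The systems in the Appendix are periodic pencils in the sense of Etingof and Varchenko \cite{EV}, and our use of growth filtrations is inspired by the link between WKB asymptotics and harmonic maps to buildings \cite{KNPS}.

\section{Cyclotomic Hecke algebras}

Let $W\subset\mathrm{GL}(V)$ be an irreducible complex reflection group, with field of definition $K$ and braid group $B$. For each reflecting hyperplane $H=\ker\alpha_H$, let $W_H$ be its pointwise stabilizer and $e_H:=|W_H|$. We write $\mu(K)$ for the group of roots of unity of $K$, and $\zeta_d:=\exp(2\pi i/d)$.

A cyclotomic specialization $\phi$ is given by integers $n_{H,j}$ $(0\le j<e_H)$ depending only on the orbit of $H$. Set $m_{H,j}:=|\mu(K)|\,n_{H,j}$. The \emph{cyclotomic Hecke algebra} $\cH_\phi$ is the quotient of $\Z_K[y,y^{-1}]B$ by the relations
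$$\prod_{j=0}^{e_H-1}\bigl(\mathbf s_H-\zeta_{e_H}^j\,y^{m_{H,j}}\bigr)=0,$$
where $\mathbf s_H$ is a generator of the monodromy around $H$.

The algebra $\cH_\phi$ is free of rank $|W|$ and has a canonical symmetrizing form $t$. These are the conjectures of \cite{BMR} and \cite{BMM}, which are assumed in \cite{Ch1} and are now theorems for all $W$ (cf.\ \cite{CCPP}). The algebra $K(y)\cH_\phi$ is split semisimple, and $y\mapsto1$ identifies its irreducible characters $\chi_\phi$ with the characters $\chi\in\Irr(W)$ (cf.\ \cite{Ch2}). We have $t=\sum_\chi\chi_\phi/s_\chi$, where the \emph{Schur element} $s_\chi$ is a Laurent polynomial in $y$. We define
$$a_\chi:=\mathrm{val}_y(s_\chi)\quad\textrm{and}\quad A_\chi:=\deg_y(s_\chi).$$
Thus $A_\chi-a_\chi$ is the number of roots of $s_\chi$ in $\C^\times$. By \cite[Prop.\ 4.4.6]{Ch2}, the full twist $\boldsymbol\pi\in B$ acts on $\chi_\phi$ by the scalar
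\begin{equation}\label{twist}
t(\boldsymbol\pi)\,y^{a_\chi+A_\chi}.
\end{equation}

The \emph{Rouquier blocks} are the blocks of $\cH_\phi$ over the ring
$$\mathcal R:=\Z_K[y,y^{-1},(y^n-1)^{-1}_{n\ge1}].$$
If $\mathfrak p$ is a non-zero prime ideal of $\Z_K$, then $\mathcal R_{\mathfrak p\mathcal R}$ is a discrete valuation ring. We will use \cite[Prop.\ 4.2]{Ch1}, combined with the description of blocks by the Brauer graph, in the following form.

\begin{proposition}\label{brauer}
The Rouquier blocks are the classes of the equivalence relation generated by the pairs $(\chi,\psi)$ such that, for some $\mathfrak p$, the reductions of $\chi_\phi$ and $\psi_\phi$ modulo $\mathfrak p\mathcal R_{\mathfrak p\mathcal R}$ have a common composition factor.
\end{proposition}

Multiplying all the $n_{H,j}$ by an integer $N>0$ amounts to replacing $y$ with $y^N$. This multiplies $a$ and $A$ by $N$ and does not change the Rouquier blocks.

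\section{Calogero--Moser families}

Let $s$ be an indeterminate. Set $\delta:=\prod_H\alpha_H^{e_H}$ and $V^\reg:=\{\delta\ne0\}$. Let $\kappa_H\in\C W_H$ be the element which acts on the character $\det^j$ by $e_Hm_{H,j}$. The \emph{rational Cherednik algebra} $\bH$ is the subalgebra of $\C[s]\otimes D(V^\reg)\rtimes W$ generated by $s$, $\C[V]$, $W$ and the Dunkl operators
$$\partial_v-s\sum_H\frac{\alpha_H(v)}{\alpha_H}\,\kappa_H\qquad(v\in V).$$
It is graded by \emph{weight}: linear forms have weight $1$, the $\partial_v$ have weight $-1$, and $s$ and $W$ have weight $0$. It has a filtration $F_d$ by \emph{order}: $s$ and the $\partial_v$ have order $1$, while functions and $W$ have order $0$. We denote symbols by $\sigma$. The algebra $\gr\bH$ is the Cherednik algebra ``at $t=0$'' over a line of parameters.

Let $Z$ be the centre of $\gr\bH$ and $\cZ:=\mathrm{Spec}\,Z$. Let $e$ be the trivial idempotent of $W$, and set
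$$\bU:=e\bH e\ \subset\ \mathcal D:=\C[s]\otimes D(V^\reg/W),\qquad P:=\C[V]^W\otimes\C[V^*]^W.$$
The following facts can be found in \cite{EG,BR2}.
\begin{itemize}
\item We have $\gr\bU=Z$, and $Z$ is free of finite rank over $P[s]$.
\item The fibres of $s:\cZ\to\C$ are normal and Gorenstein. The fibre at $0$ is $Y:=(V\oplus V^*)/W$.
\item The open subset $\{\delta\neq0\}$ of $\cZ$ is $T^*(V^\reg/W)\times\C$, as a Poisson variety. The same holds for $V^*$ and its discriminant $\delta^*$.
\end{itemize}

Let $\chi\in\Irr(W)$ be afforded by $E_\chi$. The Verma module $\Delta(\chi)=\C[s]\otimes\C[V]\otimes E_\chi$ restricts on $V^\reg$ to the connection
$$d+s\theta_\chi,\qquad\theta_\chi:=\sum_H\kappa_H\,d\log\alpha_H .$$
Its monodromy at $s\in\C$ has character $\chi_\phi$, specialized at $y=e^{2\pi is}$ \cite{BMR,GGOR}. Let $c_\chi\in\Z$ be the scalar by which $\sum_H\kappa_H$ acts on $E_\chi$. The Euler vector field belongs to $\bH$ and acts on the part of $\Delta(\chi)$ of polynomial degree $j$ by $sc_\chi+j$.

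An element $f\in Z$ of weight $0$, homogeneous of order $d$, acts on $\gr\Delta(\chi)$ by a scalar $\Omega_\chi(f)s^d$. Extended by zero on the other weights, $\Omega_\chi$ defines a point $o_\chi$ of the fibre $s=1$, fixed by the torus which gives the weight grading.

\begin{definition}
Two characters $\chi,\psi$ belong to the same Calogero--Moser family if $o_\chi=o_\psi$.
\end{definition}

This is the usual definition (cf.\ \cite{Bo}). We have attached $m_{H,j}$ to the character $\det^j$ in both algebras, which accounts for the relabelling $k\mapsto k^\sharp$ in \cite{Ma,Bo}. The families do not change when the $m_{H,j}$ are rescaled.

Set $M_\chi:=e\Delta(\chi)$. An element $u\in F_d\bU$ of weight $0$ acts on each graded piece of $M_\chi$ by a polynomial matrix of the form
\begin{equation}\label{leading}
\Omega_\chi(\sigma_d(u))\,s^d\cdot\mathrm{Id}+O(s^{d-1}).
\end{equation}
Taking for $u$ the Euler field, we see that $c_\chi$ depends only on the family of $\chi$. Since $\boldsymbol\pi$ acts on $\chi_\phi$ by $y^{c_\chi}$, formula (\ref{twist}) gives the following known result.

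\begin{proposition}\label{sum}
The function $a+A$ is constant on the Calogero--Moser families.
\end{proposition}

Finally, suppose that $s$ is specialized to an irrational number, or that we work over $\C(s)$. Comparing Euler eigenvalues shows that category $\mathcal O$ is then semisimple, with simple objects the Verma modules. As none of these is killed by $e$, we have $\bH e\bH=\bH$ by \cite[Thm.\ 4.1]{BE}. In particular, over $\C[s]$, the ideal $\bH e\bH$ contains a non-zero polynomial in $s$. Away from its roots, we identify $\bH$-modules with $\bU$-modules.

\section{Shift bimodules}

If $X$ is an object depending on $s$, we denote by $X^{[N]}$ the object obtained by replacing $s$ with $s+N$.

Fix a hyperplane $H$ and set $m_j:=m_{H,j}$, $k_j:=sm_j+j/e_H$, $z:=\alpha_H^{e_H}$ and $\xi:=z\partial_z$. The map $V/W_H=H\times\C\to V/W$ is \'etale at the generic point of $z=0$. There we can expand any $b\in\mathcal D$ as a Laurent series $\sum_iz^ib_i$, where $b_i$ is a polynomial in $\xi$ and $s$ whose coefficients are rational differential operators on $H$. By \cite[Thm.\ 3.2]{BE}, the completion of $\bU$ at this point is the filtered algebra generated by $s$, the functions, the differential operators on $H$, $\xi$ and $z^{-1}\prod_j(\xi-k_j)$.

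\begin{definition}
For $N\in\Z$, let $B_N$ be the set of all $b\in\mathcal D$ which, for every $H$ and $j$, map $z^{k_j}\C(H)[[z]][s]$ to $z^{k_j+Nm_j}\C(H)[[z]][s]$.
\end{definition}

Equivalently, each $b_i$ is divisible by
\begin{equation}\label{local}
\prod_j\ \prod_{0\le l<Nm_j-i}(\xi-k_j-l).
\end{equation}
We have $\bU\subset B_0$. If $b\in B_N$ and $b'\in B_{N'}$, then $b*b':=b^{[N']}b'$ belongs to $B_{N+N'}$. Each $F_dB_N$ is a reflexive $\C[V]^W$-module, because it is defined by conditions in codimension one.

In the same coordinates, $\cZ$ is the product of $T^*H$ with the hypersurface $zw=\prod_j(\xi-sm_j)$. If the integer $\nu$ occurs $\mu_\nu>0$ times among the $m_j$, then the equations $z=0$, $\xi=s\nu$ define a prime divisor $D_{H,\nu}$ of $\cZ$. Along it, $\xi-s\nu$ and $z$ vanish to the orders $1$ and $\mu_\nu$. These divisors are the components of $\delta=0$. Summing over the orbits of hyperplanes, we set
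$$D:=\sum_{H,\nu}\nu\mu_\nu D_{H,\nu},\qquad Z_N:=H^0(\cZ,\mathcal O_\cZ(-ND)).$$
Taking symbols in (\ref{local}) shows that $\gr B_N\subset Z_N$, with equality over an open subset $O\subset V/W$ which contains $V^\reg/W$ and whose complement has codimension at least $2$. In particular, $B_0=\bU$. Moreover, $B_N$ is finitely generated over $P[s]$, with $\C[V]^W$ acting on the left and $\C[V^*]^W$ on the right.

\begin{proposition}\label{geometry}
After multiplying the $n_{H,j}$ by a suitable positive integer, the following hold.
\begin{enumerate}
\item For all $N\in\Z$, the module $Z_N$ is invertible over $s\ne0$.
\item For all $N\in\Z$, we have $\gr B_N=Z_N$.
\item Let $c\in\Z$. Let $\bar R$ be the quotient of $R:=\bigoplus_{N\ge0}Z_N$ by the ideal generated by $s$ and by the elements of each $Z_N$ of weight different from $Nc$. Then there exists $f\in\bar R_{N_0}$, with $N_0>0$, such that $\bar R_{N+N_0}=f\bar R_N$ for large $N$. The same holds for $\bigoplus_{N\le0}Z_N$, with $N_0<0$.
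\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry, we may assume $N\ge0$. Since $Y$ has canonical singularities, the pair $(\cZ,Y)$ is plt near $Y$ by inversion of adjunction \cite[Thm.\ 5.50]{KM}. It is plt everywhere, because the order grading contracts $\cZ$ into $Y$. So $\cZ$ is klt, and therefore $R$ is finitely generated (\cite{BCHM}, \cite[Ex.\ 90]{Ko}). The morphism $\pi:\cX:=\mathrm{Proj}\,R\to\cZ$ is small \cite[Lemma 6.2]{KM}.

After passing to a multiple of the parameters, we have $Z_N=H^0(\cX,\cL^N)$ for a $\pi$-ample line bundle $\cL$. The variety $\cX$ is klt, hence Cohen--Macaulay. By Kawamata--Viehweg vanishing, $R^i\pi_*\cL^N=0$ for $i>0$.

Let $\cX_0$ be the fibre $s=0$. The pair $(\cX,\cX_0)$ is plt, so $\cX_0$ is normal and $\cX_0\to Y$ is a crepant birational morphism. This has two consequences.
\begin{itemize}
\item[(a)] By \cite{IR}, the centre of an exceptional divisor of $\cX_0\to Y$ is the image of the fixed space in $V\oplus V^*$ of a reflection of $W$. Hence no divisor of $\cX_0$ lies over the complement of $O$.
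\item[(b)] The weight torus has finitely many fixed points on any $\Q$-factorial terminalization of $Y$ \cite[\S2.2]{BST}. One of these dominates $\cX_0$. By Borel's fixed point theorem, the torus has finitely many fixed points on $\cX_0$.
\end{itemize}

\emph{Proof of 3.} The algebra $\bar R_0$ is finite-dimensional, and $\mathrm{Proj}\,\bar R$ consists of fixed points of $\cX_0$. By (b), it is finite. We take for $f$ a homogeneous element vanishing at none of its points.

\emph{Proof of 1.} Over $s\ne0$, the order grading identifies $\cX$ with $\cX_1\times\C^\times$, where $\cX_1$ is the fibre $s=1$. So $\cX_1$ is klt, and small over the corresponding fibre of $\cZ$. Let $\lambda$ be the Liouville form of $T^*(V^\reg/W)$. Locally it is $\xi\,d\log z$ plus a regular form, so it has a logarithmic pole along $D_{H,\nu}$ with residue $\nu\mu_\nu$.

Thus, if $g$ is a rational function generating $\cL$ locally on $\cX_1$, the form $\lambda-d\log g$ is regular in codimension one. By the extension theorem for klt varieties \cite[Thm.\ 1.4]{GKKP}, it is regular on a resolution of $\cX_1$. These forms define a holomorphic connection on the pull-back of $\cL$, which therefore has degree $0$ on every complete curve. As $\cL$ is $\pi$-ample, $\pi$ contracts no curve of $\cX_1$. Hence $\pi$ is an isomorphism over $s\ne0$.

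\emph{Proof of 2.} Let $\Sigma\subset\mathrm{Spec}\,P[s]$ be the support of $Z_N/\gr B_N$. It lies over the complement of $O$. We claim that it is also contained in $\{\delta^*=0\}$.

For $u\in\bU$, the map $b\mapsto u*b-b*u$ induces on $\gr B_N$ the operator
$$\beta\mapsto\{\sigma(u),\beta\}+N\,\frac{\partial\sigma(u)}{\partial s}\,\beta .$$
By the Leibniz rule, this operator preserves the localizations of $\gr B_N$ at the primes of height one of $Z$. So it preserves their intersection $Z_N$, and the annihilator of $Z_N/\gr B_N$ is a Poisson ideal. Each fibre of $s$ on $\{\delta^*\ne0\}\subset\cZ$ is smooth, connected and symplectic, and meets $\{\delta\neq0\}$. Hence the zero set of this ideal avoids it, which proves the claim.

By the claim, part 1 and (a), the preimage of $\Sigma$ in $\cX$ has codimension at least $3$. Let $\Sigma^c$ be the complement of $\Sigma$. Since $\cX$ is Cohen--Macaulay, we obtain
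$$H^1(\Sigma^c,Z_N)=H^1(\cX,\cL^N)=0 .$$
Consider the Rees module $\hat B:=\bigoplus_dF_dB_N\,\hbar^d$. Its quotients $\hat B/\hbar^l\hat B$ are graded modules over $P[s]$, with $s$ acting as $\hbar s$. On $\Sigma^c$ they are successive extensions of copies of $Z_N$. Thus any $\beta\in Z_N$, homogeneous of order $d$, lifts to a section of degree $d$ of $\hat B/\hbar^{d+1}\hat B$ over $\Sigma^c$. Restricted to $O\times V^*/W\times\C$, this section is a section over $O$ of the reflexive module $F_dB_N$. So it is an element of $F_dB_N$, with symbol $\beta$.
\end{proof}

From now on, we assume that the parameters are as in Proposition~\ref{geometry}.

\section{Functions $a$ and $A$}

Fix $\chi\in\Irr(W)$ and set $M:=M_\chi$, $c:=c_\chi$. Let $M_{\min}$ be the lowest non-zero graded piece of $M$, and $j_0$ its degree. Throughout this section, $C$ and $O(1)$ denote bounds independent of $N$.

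Over $\C(s)$, the $\bU^{[N]}$-module $B_NM\subset M[\delta^{-1}]$ is graded and finitely generated over $\C[V]^W$, so it belongs to category $\mathcal O$. Its localization is $M[\delta^{-1}]$. Since $y=e^{2\pi is}$ is invariant under $s\mapsto s+N$, comparing monodromies shows that $B_NM\simeq M^{[N]}$. We obtain isomorphisms of $\mathcal D$-modules over $\C(s)$
$$\iota_N:M^{[N]}[\delta^{-1}]\longrightarrow M[\delta^{-1}],$$
unique up to scalars. We normalize them so that $\iota_{N+N'}=\iota_{N'}\iota_N^{[N']}$. For $b\in B_N$, we set
$$\tau(b):=\iota_N^{-1}\circ b:\ \C(s)M\longrightarrow\C(s)M^{[N]}.$$
Then $\tau(b*b')=\tau(b)^{[N']}\tau(b')$ for $b'\in B_{N'}$. If $b$ has weight $Nc+i$, then $\tau(b)$ raises the polynomial degree by $i$.

Let $B_N^c$ be the part of $B_N$ of weight $Nc$, and let $T_N$ be the $\C[s]$-module formed by the matrices of $\tau(B_N^c)$ on $M_{\min}$. It is finitely generated and non-zero. Let $g_N\in\C(s)$ generate the fractional ideal spanned by the entries of these matrices. For $N\ge0$, we define
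$$r_N:=g_N\,g_{-N}^{[N]}\in\C(s).$$
The degree of a rational function is the degree of its numerator minus that of its denominator. Since $M$ is absolutely simple over $\C(s)$, we can fix a non-zero polynomial $q(s)$ such that
\begin{equation}\label{q}
q\in\bH e\bH,\qquad qM\subset\bU M_{\min},\qquad q\End_{\C[s]}(M_{\min})\subset T_0 .
\end{equation}

\begin{px}{\small
Let $W$ be cyclic and $\chi=\det^j$. Then $M=z^{k_j}\C[s,z]$, and (\ref{local}) gives
$$g_N=\prod_i\ \prod_{0\le l<N(m_i-m_j)}(k_j-k_i-l).$$
So $\deg r_N=N\sum_i|m_i-m_j|$. On the other hand, we have $s_\chi=\prod_{i\ne j}(1-\zeta_{|W|}^{j-i}y^{m_j-m_i})$, whence $A_\chi-a_\chi=\sum_i|m_i-m_j|$.}
\end{px}

\begin{proposition}\label{order}
There exists $C$ such that, whenever $-N+C<\re s_0<-C$, the functions $r_N(s)$ and $s_\chi(e^{2\pi is})$ have the same order at $s_0$.
\end{proposition}

\begin{proof}
Take $C>j_0$, and greater than the modulus of every root of $q$. We work over $\mathfrak o:=\C[[s-s_0]]$, in the deformed categories $\mathcal O^-$ of $\bH$ and $\mathcal O^+$ of $\bH^{[N]}$. Both have an exact functor $\KZ$ to modules over the same algebra $\cH:=\mathfrak o\cH_\phi$, and $\KZ$ depends only on the restriction to $V^\reg$. In $\mathcal O^\pm$, this functor is represented by a projective object $P^\pm$ with $\KZ(P^\pm)=\cH$. Moreover, $P^\pm$ is filtered by Verma modules, those whose lowest Euler eigenvalue has smaller real part coming first, and those with the same lowest eigenvalue forming a direct sum (\cite[\S\S2, 5]{GGOR}, \cite[\S5.2]{Ro2}).

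Over the fraction field of $\mathfrak o$, write $\cH=\bigoplus_\psi\mathsf E_\psi\otimes\mathsf E_\psi^*$, where $\mathsf E_\psi$ affords $\psi_\phi$. The multiplicity space of $M_\psi$ in $P^-$, and that of $M_\psi^{[N]}$ in $P^+$, is then $\mathsf E_\psi^*$. We regard
$$S^-:=\KZ(M)\quad\textrm{and}\quad S^+:=\KZ(M^{[N]})$$
as lattices in $\mathsf E_\chi$, by means of $\iota_N$. The subquotients of type $\chi$ in $P^-$ and $P^+$ are $M\otimes L^-$ and $M^{[N]}\otimes L^+$, for two lattices $L^\pm\subset\mathsf E_\chi^*$. Define the fractional ideals
$$I:=\langle L^+,S^-\rangle,\qquad I':=\langle L^-,S^+\rangle .$$

\emph{Step 1: $II'=s_\chi\mathfrak o$.} Let $\cH_{\le c}$ be the intersection of $\cH$ with the sum of the components $\psi$ such that $c_\psi\le c$. Define $\cH_{<c}$, $\cH_{\ge c}$ and $\cH_{>c}$ similarly. As $\re s_0<0<\re(s_0+N)$, the functor $\KZ$ sends the filtration of $P^+$ to $(\cH_{\le c})_c$ and that of $P^-$ to $(\cH_{\ge c})_c$.

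The form $t$ puts $\cH_{\le c}/\cH_{<c}$ and $\cH_{\ge c}/\cH_{>c}$ in perfect duality. These modules are the direct sums of their components, and their components of type $\chi$ are $S^+\otimes L^+$ and $S^-\otimes L^-$. On these, the pairing is
$$(v\otimes l,\ v'\otimes l')\mapsto\langle l,v'\rangle\langle l',v\rangle/s_\chi .$$
Its values generate $\mathfrak o$, as required.

\emph{Step 2: $I\subset g_N\mathfrak o$.} The module $Q:=B_NM$ belongs to $\mathcal O^+$, and $\KZ(Q)=S^-$. By (\ref{q}), we have $Q=B_NM_{\min}$, and the lowest graded piece of $Q$ is $g_NM_{\min}^{[N]}$. Each $v\in S^-$ defines a morphism $P^+\to Q$. Over the fraction field, it is the contraction with $v$ on the component $\chi$, and it is zero on the other components. Its image therefore contains $\langle L^+,v\rangle M^{[N]}$, which gives the inclusion.

\emph{Step 3: $g_NI'\subset s_\chi\mathfrak o$.} Now let $Q:=B_NP^-\in\mathcal O^+$, so that $\KZ(Q)=\cH$. Let $w\otimes l\in M_{\min}\otimes L^-$. Lift it to an element $x$ in the corresponding step of the filtration of $P^-$, lying in the generalized Euler eigenspace for the eigenvalue $s_0c+j_0$ modulo $s-s_0$.

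Apart from $w\otimes l$, the components of $x$ have types $\psi$ with $c_\psi>c$, and polynomial degree $j_0-s_0(c_\psi-c)$. An element $b\in B_N^c$ sends such a component to the degree
$$j_0-(s_0+N)(c_\psi-c),$$
which has negative real part. So $b$ kills it, and $bx=\tau(b)w\otimes l$. It follows that $Q$ contains $g_NM^{[N]}_{\min}\otimes L^-$, and hence $g_NM^{[N]}\otimes L^-$. Applying $\KZ$, we get $g_NS^+\otimes L^-\subset\cH$. The inclusion follows by applying $t$.

Exchanging the two parameters, we also have $I'\subset g_{-N}^{[N]}\mathfrak o$ and $g_{-N}^{[N]}I\subset s_\chi\mathfrak o$. Steps 1 and 2 now give $s_\chi\in r_N\mathfrak o$, while Steps 1 and 3 give $r_Ns_\chi\in s_\chi^2\mathfrak o$.
\end{proof}

\begin{corollary}\label{degree}
We have $\deg r_N=N(A_\chi-a_\chi)+O(1)$.
\end{corollary}

\begin{proof}
By (\ref{q}) and the multiplicativity of $\tau$, both $q^{[N]}r_N$ and $(q^2r_1)^{[N]}r_N/r_{N+1}$ are polynomials. So $r_N$ has a bounded number of poles. Its zeros have bounded multiplicities, lie in finitely many classes modulo $\Z$, and have real part between $-N-O(1)$ and $O(1)$. Thus only a bounded number of them lie outside the strip of Proposition~\ref{order}. The function $s_\chi(e^{2\pi is})$ has $A_\chi-a_\chi$ zeros per period.
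\end{proof}

\begin{definition}
An element $b\in B_N$, homogeneous for the weight, is good if $\sigma(b)$ generates $Z_N$ at the point $o_\chi$.
\end{definition}

Good elements exist for all $N$, by Proposition~\ref{geometry}. Let $b\in B_N$ and $b'\in B_{-N}$ be good. Then $\sigma(b)\sigma(b')$ does not vanish at the fixed point $o_\chi$, so it has weight $0$. By (\ref{leading}), neither $b'*b$ nor $b*b'$ kills $M_{\min}$. Hence the weights of $b$ and $b'$ are at least $Nc$ and $-Nc$, and they are equal to these numbers.

\begin{proposition}\label{good}
For all $N\ge0$, there exist good elements of $B_N$ and $B_{-N}$ whose orders have sum at most $\deg r_N+O(1)$.
\end{proposition}

\begin{proof}
Let $\Gamma:=\C[\hbar,\hbar s]$, a polynomial ring in two variables of degree $1$, and $\mathfrak m:=(\hbar,\hbar s)$. Set
$$\hat T_N:=\bigoplus_d\tau(F_dB_N^c)|_{M_{\min}}\,\hbar^d .$$
This is a finitely generated, graded, torsion-free $\Gamma$-module of rank $(\dim M_{\min})^2$. Its bidual $\hat T_N^{**}$ is free, and $\hat T_N^{**}/\hat T_N$ has finite length and is supported at $\mathfrak m$.

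We first show that this length is bounded. By Proposition~\ref{geometry}(2), the algebra $\bigoplus_{N\ge0}\hat T_N/\mathfrak m\hat T_N$ is a quotient of the subalgebra of $R/sR$ formed by the elements of weight $Nc$ in each degree $N$. Consider a product in this subalgebra of two elements which do not have these weights. One of the factors has smaller weight, and we can lift the product so that this factor acts first and kills $M_{\min}$. So our algebra is a quotient of $\bar R$.

Lift the element $f$ of Proposition~\ref{geometry}(3) to $\hat T_{N_0}$. For large $N$, left multiplication by this lift is a $\Gamma$-linear map $\hat T_N\to\hat T_{N+N_0}$, which is surjective at $\mathfrak m$ by Nakayama's lemma. Comparing ranks, it is an isomorphism at $\mathfrak m$. Hence the length is eventually periodic. The same argument applies to $N\le0$.

The greatest common divisor of the entries of the elements of $\hat T_N$ has the form $\hat g_N=g_N\hbar^{d_N}$ with $d_N\in\Z$. Let $\mathsf M$ be the algebra of matrices over $\Gamma$ of size $\dim M_{\min}$. By (\ref{q}), we have $\hat q\,\mathsf M\subset\hat T_0$, where $\hat q:=q\hbar^k$ for some fixed $k$. Therefore
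$$\hat q^{[N]}\hat q\,\hat g_N\,\mathsf M\ \subset\ \hat T_N^{**}\ \subset\ \hat g_N\,\mathsf M .$$
Taking determinants, we see that a homogeneous basis of $\hat T_N^{**}$ has degrees between $d_N$ and $d_N+C$. By the bound on the length, after inverting $\hbar s$, the module $\hat T_N$ is spanned by its elements of degree at most $d_N+O(1)$.

Now let $b\in B_N$ and $b'\in B_{-N}$ be good, of orders $d$ and $d'$. By (\ref{leading}), the matrix $\tau(b'*b)\hbar^{d+d'}$ is non-zero modulo $\hbar$ in $\mathsf M$. Its entries are multiples of $r_N\hbar^{d_N+d_{-N}}$, which has order $d_N+d_{-N}-\deg r_N$ along $\hbar=0$. Hence
$$d_N+d_{-N}\le\deg r_N .$$
Write $\tau(b)\hbar^d$ as a combination, with coefficients in $\Gamma[(\hbar s)^{-1}]$, of elements coming from operators $b_i\in B_N^c$ of order at most $d_N+O(1)$. Multiplying by $\tau(b')^{[N]}\hbar^{d'}$ and using (\ref{leading}), we find that $\sigma(b')\sigma(b_i)$ does not vanish at $o_\chi$ for some $i$. So this $b_i$ is good. In the same way, $B_{-N}$ has a good element of order at most $d_{-N}+O(1)$.
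\end{proof}

\begin{proposition}\label{difference}
The function $A-a$ is constant on the Calogero--Moser families.
\end{proposition}

\begin{proof}
Suppose that $o_\psi=o_\chi$, and let $r_N^\psi$ be the function attached to $\psi$. The elements $b\in B_N$ and $b'\in B_{-N}$ given by Proposition~\ref{good} are also good for $\psi$. So $b'*b$ acts on the lowest piece of $M_\psi$ by a non-zero polynomial matrix of degree at most $\deg r_N+O(1)$. The entries of this matrix are polynomial multiples of $r_N^\psi$. Hence $\deg r_N^\psi\le\deg r_N+O(1)$, and Corollary~\ref{degree} gives $A_\psi-a_\psi\le A_\chi-a_\chi$. We conclude by symmetry.
\end{proof}

We will need one more property of $\iota_N$. We regard it as a matrix with entries in $\C(s)\otimes\C[V^\reg]$. The degree of a matrix is the largest degree in $s$ of its entries.

\begin{lemma}\label{bounded}
The sum $\deg\iota_N+\deg\iota_N^{-1}$ is bounded for $N\ge0$.
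\end{lemma}

\begin{proof}
Choose $j$ such that $M_{\le j}$ generates $M$ over $\C[V]^W$. Let $b\in B_N$ and $b'\in B_{-N}$ be good, of orders $d$ and $d'$. Let $X$ and $X'$ be the matrices of $\tau(b)$ and $\tau(b')^{[N]}$ on $M_{\le j}$. By (\ref{leading}), we have
$$\deg X^{-1}\le\deg X'-d-d',\qquad\deg X'^{-1}\le\deg X-d-d'.$$
Since $M$ is absolutely simple over $\C(s)$, each matrix unit of $M_{\le j}$, multiplied by a suitable non-zero polynomial, is induced by some $u\in\bU$. The element $b'*u*b$ has order at most $d+d'+C$, so it acts by a matrix of at most this degree. Letting the matrix unit vary, we get $\deg X+\deg X'\le d+d'+C$.

On $M_{\le j}$ we have $\iota_N=bX^{-1}$ and $\iota_N^{-1}=b'^{[N]}X'^{-1}$. An operator of order $d$ raises the degree in $s$ by at most $d$. Therefore
$$\deg\iota_N+\deg\iota_N^{-1}\le d+d'+\deg X^{-1}+\deg X'^{-1}\le C.\qedhere$$
\end{proof}

\section{Complex reflection groups}

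We can now prove our main result.

\begin{theorem}\label{main}
Let $W$ be an irreducible complex reflection group, $\phi$ a cyclotomic specialization and $\chi,\psi\in\Irr(W)$.
\begin{enumerate}
\item If $\chi$ and $\psi$ belong to the same Rouquier block of $\cH_\phi$, then they belong to the same Calogero--Moser family.
\item If $\chi$ and $\psi$ belong to the same Calogero--Moser family, then
$$a_\chi=a_\psi\quad\textrm{and}\quad A_\chi=A_\psi .$$
\end{enumerate}
\end{theorem}

\begin{proof}
Both assertions are unchanged when the parameters are multiplied by a positive integer. The second follows from Propositions~\ref{sum} and~\ref{difference}.

For the first, we may assume by Proposition~\ref{brauer} that the reductions of $\chi_\phi$ and $\psi_\phi$ at some $\mathfrak p$ have a common composition factor $\mathsf D$. The trace map shows that $\End(\mathsf D)$ has the trivial representation of $B$ as a quotient. So the $B$-module $\Hom(\chi_\phi,\psi_\phi)$ contains an invariant $\mathcal R_{\mathfrak p\mathcal R}$-lattice which maps onto the trivial representation over the residue field.

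Choose $s_0\in\C$ such that $y_0:=e^{2\pi is_0}$ is transcendental. Embed $K(y)$ in $\C$ by $y\mapsto y_0$, and extend the absolute value defined by $\mathcal R_{\mathfrak p\mathcal R}$ to an ultrametric absolute value $|\cdot|_p$ on $\C$. The residue of $y_0$ is transcendental over the prime field. Hence $|y_0|_p=|1-\zeta y_0|_p=1$ for every root of unity $\zeta$.

The operators $\theta_\chi(v)$, for $v\in V$, commute at each point of $V^\reg$. Up to sign, their joint eigenvalues form the support of $\gr M_\chi$ in the open subset $T^*(V^\reg/W)$ of the fibre $s=1$. On this support, any $f\in Z$ of weight $0$ takes the value $\Omega_\chi(f)$.

Suppose that $o_\chi\ne o_\psi$, and fix $x\in V^\reg$. Then $\theta_\chi$ and $\theta_\psi$ have no common joint eigenvalue at $x$. So, for general $v$, the operators $\theta_\chi(v)$ and $\theta_\psi(v)$ have no common eigenvalue at $x$. Let $\theta$ be the form
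$$X\mapsto\theta_\psi X-X\theta_\chi$$
on $\Hom(E_\chi,E_\psi)$, restricted to the line $x+\C v$. Its determinant is not zero. As $v$ is general, its residues, including the one at infinity, are semisimple with integer eigenvalues.

Normalize the matrices $\iota_1$ of $\chi$ and $\psi$ so that they are polynomial in $s$ and vanish identically for no value of $s$. For $s\notin\Q$, they are then non-zero morphisms between simple equivariant connections, so they are invertible on $V^\reg$. The map
$$S:X\mapsto\iota_{1,\psi}^{-1}\,X\,\iota_{1,\chi}$$
sends the solutions of $d+s\theta$ to those of $d+(s+1)\theta$. By Lemma~\ref{bounded}, all the hypotheses of Theorem~\ref{fuchs} of the Appendix are satisfied. That theorem gives $\det\theta=0$, a contradiction.
\end{proof}

\begin{px}{\small
Let $W$ be cyclic of order $6$, with $n_0=n_1$ and $n_1,\dots,n_5$ distinct. The fibre $s=1$ of $\cZ$ is $zw=\prod_j(\xi-m_j)$, so $\{1,\det\}$ is a Calogero--Moser family. As $1-\zeta_6$ is a unit, the differences of the parameters of $\cH_\phi$ are units of $\mathcal R$, and all Rouquier blocks are singletons. Thus the converse of the first assertion is false.}
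\end{px}

\begin{corollary}\label{coxeter}
The Calogero--Moser families of a finite Coxeter group with equal non-zero parameters are Lusztig's families.
\end{corollary}

\begin{proof}
We may assume that $W$ is irreducible, with $n_{H,0}=1$ and $n_{H,1}=0$. Lusztig's families are then the Rouquier blocks \cite{Ro1,MR}, and Lusztig's invariant is $\mathbf a_\chi=-a_\chi/|\mu(K)|$. Let $\mathbf b_\chi$ be the valuation of the fake degree of $\chi$. We have $\mathbf a_\chi\le\mathbf b_\chi$ for all $\chi$, and every Lusztig family contains a character for which equality holds \cite[\S6.5]{GP}.

By Theorem~\ref{main}, a Calogero--Moser family $\mathcal F$ is a union of Lusztig families with the same value of $\mathbf a$. Each of them contains a character at which $\mathbf b$ takes its minimum on $\mathcal F$. By a theorem of Bonnaf\'e and Rouquier \cite[Thm.\ 9.6.1]{BR1}, there is only one such character in $\mathcal F$. So $\mathcal F$ is a single Lusztig family.
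\end{proof}

Unequal parameters occur only in the types $B_n$, $I_2(2m)$ and $F_4$, where the conjecture of Gordon and Martino was already known (cf.\ \cite{GM,BT}).

\section{Appendix}

Let $X$ be the complement in $\mathbb P^1$ of a finite set containing $\infty$, and let $E$ be a finite-dimensional complex vector space. Let $\theta=\theta(t)dt$ be a rational form with values in $\End(E)$, regular on $X$. We assume that it has at most simple poles, and that its residues are semisimple with integer eigenvalues. Let $U_s$ be the local system of solutions of $m'+s\theta m=0$.

Let $|\cdot|_p$ be an ultrametric absolute value on $\C$, with valuation ring $\mathfrak O$. The symbol $|\cdot|$ keeps its usual meaning.

\begin{theorem}\label{fuchs}
Suppose that the following conditions hold.
\begin{enumerate}
\item There is a rational matrix $S(s,t)$, regular and invertible for $s\notin\Q$ and $t\in X$, which maps $U_s$ to $U_{s+1}$. The matrices $S_l:=S(s+l-1,t)\cdots S(s,t)$ are such that $\deg S_l+\deg S_l^{-1}$ is bounded.
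\item The number $y_0=e^{2\pi is_0}$ satisfies $|y_0|_p=|1-\zeta y_0|_p=1$ for every root of unity $\zeta$.
\item The local system $U:=U_{s_0}$ contains a local system of free $\mathfrak O$-lattices which maps onto the constant local system $\mathfrak O/\varpi\mathfrak O$, for some $\varpi$ with $0<|\varpi|_p<1$.
\end{enumerate}
Then $\det\theta=0$.
\end{theorem}

We will use the theorem of Poincar\'e and Perron for systems (cf.\ \cite{Co}), in the following form. Let $T_l(t)$ be invertible matrices which converge uniformly on a disc to an invertible matrix $T_\infty(t)$. Let $\rho>0$ be different from the moduli of all the eigenvalues of $T_\infty(t)$. Then the solutions of $m_{l+1}=T_lm_l$ with growth rate less than $\rho$ form a subspace, whose value at step $l$ converges to the sum of the generalized eigenspaces for the eigenvalues of modulus less than $\rho$. Any complement has growth rate greater than $\rho$, and its value at step $l$ converges to the sum of the other generalized eigenspaces. The estimates are locally uniform in $t$.

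\subsection*{Step 1: Change of basis}

Let $r:=\dim E$ and $d:=\deg\det S$. Condition 1 implies that $\deg S_l^{\pm1}=\pm ld/r+O(1)$. Replace $S$ with $s^{-d}S_r$, and $(s,\theta)$ with $(s/r,r\theta)$. The hypotheses are preserved, and now $\deg S_l^{\pm1}$ is bounded.

The map $m(s,t)\mapsto S(s,t)^{-1}m(s+1,t)$ of $\C(s,t)\otimes E$ commutes with $\partial_t+s\theta$. Consider the valuation ring of $\C(s,t)$ at $s=\infty$. The sum of the images of the standard lattice under all the powers of this map is again a lattice. It is stable under the map, its inverse and $s^{-1}\partial_t+\theta$. In a basis of this lattice, $S$ and the connection take the forms
$$T=T_\infty+T_1/s+\cdots\quad\textrm{and}\quad\partial_t+s\Theta_\infty+\Theta_1+\cdots,$$
with $T_\infty$ invertible. By the Brauer--Nesbitt theorem, $\Theta_\infty$ has the same characteristic polynomial as $\theta$. The compatibility of $T$ with the connection gives
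\begin{equation}\label{flat}
[\Theta_\infty,T_\infty]=0,\qquad T_\infty'+\Theta_\infty T_\infty+[\Theta_\infty,T_1]+[\Theta_1,T_\infty]=0 .
\end{equation}
We discard a finite subset of $X$, so that the change of basis and these expansions are regular, and distinct branches of the eigenvalues of $T_\infty$, or of $\Theta_\infty$, do not meet. Taking the trace of (\ref{flat}) on a joint generalized eigenspace, with eigenvalues $f$ for $T_\infty$ and $\eta$ for $\Theta_\infty$, we get $f'/f=-\eta$.

We call \emph{levels} the distinct local harmonic functions $u=\log|f|$. Each level determines an eigenvalue $\eta_u$ of $\theta$, by $du=-\re(\eta_u\,dt)$. It also determines the sum $E_u$ of the corresponding generalized eigenspaces of $T_\infty$. The levels are bounded near the discarded points.

The points where two distinct levels take the same value form a real algebraic set. After discarding finitely many more points, it is a disjoint union of smooth arcs, which we call \emph{walls}. They cut the surface into finitely many \emph{chambers}.

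\subsection*{Step 2: Two filtrations}

Applying $S$ and its inverse to a local section $m\ne0$ of $U$ gives sections $m_l$ of $U_{s_0+l}$ for all $l\in\Z$. Set
$$\ell^\pm_m(t):=\lim_{l\to\pm\infty}|l|^{-1}\log\|m_l(t)\| .$$
By the theorem of Poincar\'e and Perron, the limit exists and equals $\pm u(t)$ for some level $u$. By the differential equation, the subharmonic functions $|l|^{-1}\log\|m_l\|$ are locally equi-Lipschitz. So $\ell^\pm_m$ is continuous and subharmonic.

On each chamber we thus obtain two filtrations $F^+$ and $F^-$ of $U$ by local subsystems. The first is indexed by the levels in increasing order, and the second by the levels in decreasing order. Their graded pieces $\gr_u^\pm$ have dimension $\dim E_u$.

We claim that, near any point $t_0$ of a chamber or of a wall, there are decompositions $U=\bigoplus_uU_u^\pm$ such that
\begin{equation}\label{split}
\log\|m_l(t)\|=l\,u(t)+o(|l|)\qquad(0\ne m\in U_u^\pm,\ l\to\pm\infty).
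\end{equation}
This is clear in a chamber. On a wall, choose a basis adapted to the filtrations $F^\pm$ on both sides. The sum of the functions $\ell^\pm_m$ over this basis is $\pm\sum_u(\dim E_u)u$, which is harmonic. So each of these subharmonic functions is harmonic, and is given by the same level on both sides. This proves the claim. The estimate (\ref{split}) is uniform for $m$ in a unit sphere and $t$ near $t_0$. Indeed, this holds off the wall, and it extends by the Lipschitz bound.

Moreover, \emph{the value of $U_u^\pm$ at step $l$ converges to $E_u$, uniformly near $t_0$}. We give the proof for $l\to+\infty$, the other case being symmetric. By the theorem of Poincar\'e and Perron, the components of $m_l$ in the $E_v$ with $v(t_0)\ne u(t_0)$ are $o(\|m_l\|)$. Any other level $v\ne u$ satisfies $\eta_v\ne\eta_u$.

Choose a direction $\epsilon\in\C^\times$ such that $\re((\eta-\eta_u)\epsilon)\ne0$ at $t_0$ for all the eigenvalues $\eta\ne\eta_u$. Write $m_l=m^>+m^\le$, where $m^>$ is the component for the eigenvalues with $\re((\eta-\eta_u)\epsilon)<0$. We use a norm for which the nilpotent part of $\Theta_\infty$ is small. We have $m_l'=-(l\Theta_\infty+O(1))m_l$, so, for fixed $\varepsilon>0$ and large $l$, the cone $\|m^>\|\ge\varepsilon\|m^\le\|$ is preserved along a fixed short segment of direction $\epsilon$. Inside this cone, $e^{-lu}\|m^>\|$ grows along the segment by a factor exponential in $l$. This is incompatible with (\ref{split}), so $m^>=o(\|m_l\|)$. The direction $-\epsilon$ deals with the remaining eigenvalues.

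\subsection*{Step 3: Volume elements}

Near $t_0$, make a change of basis which is holomorphic in $t$, followed by one of the form $1+G(t)/s$, so that $T_\infty$ and $T_1$ are block diagonal with respect to the levels. By (\ref{flat}), $\Theta_\infty$ and $\Theta_1$ are then block diagonal as well. Set
$$\delta_u:=\det(T_\infty|E_u),\qquad\alpha_u:=\tr(T_\infty^{-1}T_1|E_u).$$
Take a basis of $U_u^\pm$, with exterior product $\omega_u^\pm$. Let $J_l$ be the determinant of its $E_u$-components at step $l$. By Step 2, the other components are negligible, and
$$\frac{J_{l+1}}{J_l}=\delta_u\Bigl(1+\frac{\alpha_u}l+O(l^{-2})\Bigr),\qquad
\frac{J_l'}{J_l}=-\tr\bigl((s_0+l)\Theta_\infty+\Theta_1\,\big|\,E_u\bigr)+O(l^{-1}).$$
So $J_l/(\delta_u^l|l|^{\alpha_u})$ converges uniformly, as $l\to\pm\infty$, to a nowhere vanishing section $\rho^\pm(\omega_u^\pm)$ of $\det E_u$.

Since $\delta_u'/\delta_u=-\tr(\Theta_\infty|E_u)$, the second formula shows that $\alpha_u$ is constant. It also shows that both limits have logarithmic derivative $-\tr(s_0\Theta_\infty+\Theta_1|E_u)$. We can therefore normalize the flat sections $\omega_u^\pm$ so that
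\begin{equation}\label{norm}
\rho^+(\omega_u^+)=\rho^-(\omega_u^-)\quad\textrm{on a whole neighbourhood of }t_0 .
\end{equation}

For a set $I$ of levels, put $\omega_I^\pm:=\bigwedge_{u\in I}\omega_u^\pm$, $\delta_I:=\prod_{u\in I}\delta_u$ and $\alpha_I:=\sum_{u\in I}\alpha_u$. By Step 2, the limit of $(\omega_I^\pm)_l/(\delta_I^l|l|^{\alpha_I})$ is $\bigwedge_{u\in I}\rho^\pm(\omega_u^\pm)$. When $I$ is an initial segment for $F^\pm$, this limit is defined on the determinant of the corresponding step $F_I^\pm$, without any choice. Hence, on each chamber, $\omega_u^+\mapsto\omega_u^-$ is a canonical flat isomorphism $\det\gr_u^+\simeq\det\gr_u^-$.

\subsection*{Step 4: A subharmonic function}

Let $\Lambda\subset U$ be any local system of free $\mathfrak O$-lattices. It defines flat ultrametric norms $\|\cdot\|_p$ on the subquotients of $U$ and on their exterior powers. Near $t_0$, the functions $h^\pm(I):=\log\|\omega_I^\pm\|_p$ are submodular, by Hadamard's inequality. Set
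$$\Phi^\pm_\Lambda(t):=\mp\sum_uu(t)\,\log\|\omega_u^\pm\|_{p,\gr_u^\pm}.$$
Here $\log\|\omega_u^\pm\|_{p,\gr_u^\pm}$ is the increment of $h^\pm$ at $u$, when the levels are added in the order in which $\mp u(t)$ decreases. Thus $\Phi_\Lambda^\pm(t)$ is the Lov\'asz extension of $h^\pm$, evaluated at the vector $(\mp u(t))_u$. The Lov\'asz extension of a submodular function is convex \cite{Lov}. So both functions $\Phi_\Lambda^\pm$ are subharmonic near $t_0$, even if $t_0$ lies on a wall.

Their sum is
$$\Psi_\Lambda=\sum_uw_u\,u,\qquad w_u:=\log\|\omega_u^-\|_{p,\gr_u^-}-\log\|\omega_u^+\|_{p,\gr_u^+}.$$
By Step 3, $w_u$ is independent of the choices and constant on each chamber. Hence $\Psi_\Lambda$ is a globally defined subharmonic function outside a finite set. It is bounded near the discarded points of $X$.

\subsection*{Step 5: The poles of $\theta$}

We show that $\Psi_\Lambda$ is also bounded near each point of $\mathbb P^1\setminus X$. Let $x$ be a local coordinate there. Each level has the form $-\nu\log|x|+O(1)$, where $\nu$ is an eigenvalue of the residue. We say that this level has type $\nu$. It suffices to prove that $\sum_{u\in I}w_u=0$ whenever $I$ is the set of all levels of type at most a given integer.

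Since $s_0\notin\Q$, we have $U=\bigoplus_\nu U(\nu)$, where $U(\nu)$ consists of the solutions of the form $x^{-s_0\nu}g(x)$ with $g$ holomorphic. These are the eigenspaces of the local monodromy. For $m\in U(\nu)$, the function $x^{(s_0+l)\nu}m_l$ is holomorphic at $0$, and the maximum principle gives
$$\ell_m^\pm\le\mp\nu\log|x|+O(1).$$
Counting dimensions, we see that $F_I^+$ is the sum of the $U(\nu)$ for the types in $I$, and that $F^-_{I^c}$ is the sum of the others. By condition 2, the differences of the eigenvalues $y_0^{-\nu}$ are units. So $\Lambda$ is the direct sum of its intersections with the $U(\nu)$.

Fix a point $t$ of a chamber close to the pole. It follows that $\sum_{u\in I}w_u=\pm\log|\gamma(s_0)|_p$, where
$$\gamma(s_0):=\lim_{l\to+\infty}\frac{\omega_l}{\delta_I^l|l|^{\alpha_I}}\ \Big/\ \lim_{l\to-\infty}\frac{\omega_l}{\delta_I^l|l|^{\alpha_I}}\qquad(0\ne\omega\in\det F_I^+).$$
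This definition makes sense for all $s_0\notin\Q$. It gives a function $\gamma$ of period $1$, which is finite and non-zero outside $\Q$.

The function $\gamma$ is meromorphic on $\C$. Indeed, normalize volume elements of $F_I^+$, $F_{I^c}^-$ and $U$ by their limits at $+\infty$, $-\infty$ and $-\infty$ respectively. Each of them is holomorphic in $s_0$ in a half-plane, and extends meromorphically by the difference equation. The exterior product of the first two, divided by the third, is $\gamma^{-1}$.

Now let $\mathrm{Im}\,s_0\to\pm\infty$. All the numbers $s_0+l$ are then large, and $T(s_0+l)$ is uniformly close to $T_\infty$. So $F_I^+$ is a graph of bounded slope over $\bigoplus_{u\in I}E_u$ at every step $l\in\Z$. As in Step 3, the main component of $\omega_l$ is multiplied at each step by
$$\delta_I\bigl(1+\alpha_I/(s_0+l)+O(|s_0+l|^{-2})\bigr).$$
It is therefore proportional to $\delta_I^l(s_0+l)^{\alpha_I}(1+o(1))$, uniformly in $l$. Hence $\gamma(s_0)$ tends to $e^{\mp i\pi\alpha_I}$.

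Consequently, $\gamma$ is a rational function of $y=e^{2\pi is_0}$, of the form
$$\gamma=e^{-i\pi\alpha_I}\prod_j(1-\zeta_jy)^{\varepsilon_j},$$
where the $\zeta_j$ are roots of unity and $\sum_j\varepsilon_j=0$. Its value at $y=\infty$ shows that $e^{i\pi\alpha_I}$ is a root of unity too. By condition 2, we have $|\gamma(s_0)|_p=1$, as required.

Thus $\Psi_\Lambda$ extends to a subharmonic function on $\mathbb P^1$, so it is constant. Since both of its summands are subharmonic, \emph{$\Phi_\Lambda^+$ is harmonic for every $\Lambda$}.

\subsection*{Step 6: End of the proof}

Let $\varphi:\Lambda\to\mathfrak O/\varpi\mathfrak O$ be as in condition 3. For $|\varpi|_p\le|\varpi'|_p<1$, the preimage $\Lambda'$ of $\varpi'\mathfrak O/\varpi\mathfrak O$ is another local system of lattices. Let $j_u\ge0$ be the logarithm of the ratio of the norms defined by $\Lambda'$ and $\Lambda$ on $\det\gr_u^+$. Then
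$$g:=\sum_uj_u\,u=\Phi_\Lambda^+-\Phi_{\Lambda'}^+$$
is globally defined and harmonic outside a finite set. It is bounded near the discarded points of $X$.

Near a pole, $\varphi$ vanishes on $\Lambda\cap U(\nu)$ for $\nu\ne0$, because $1-y_0^{\nu}$ is a unit. So $j_u=0$ unless $u$ has type $0$, and $g$ is bounded there as well. Therefore $g$ is constant.

Finally, fix a chamber. Let $u$ be the first level such that $\varphi$ is surjective on the intersection of $\Lambda$ with the corresponding step of $F^+$. The value group of $|\cdot|_p$ is dense, so we can take $|\varpi'|_p$ so close to $1$ that $\Lambda$ and $\Lambda'$ have the same intersection with the preceding step. Then $j_u\neq0$, and $j_v=0$ for all $v\ne u$. Hence $u$ is constant on this chamber and $\eta_u=0$. This proves that $\det\theta=0$.\qed

\end{document}
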